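\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conjecture*}{Characteristic Numbers Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Pontryagin Numbers and Scalar Curvature]{Pontryagin Numbers and Scalar Curvature \\ in Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
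Gromov conjectured that the Euler characteristic and the Pontryagin numbers of a closed aspherical manifold with scalar curvature at least $-1$ are bounded by a dimensional constant times its volume. We disprove this conjecture in every dimension $n \geq 8$ that is divisible by four. We show that every rational combination of Pontryagin numbers, other than a multiple of the signature, can be exponentially large in the volume. The metrics come from coloring the vertices of a triangulation and cutting the manifold into color classes, the submanifolds studied by Even-Zohar and Hass (2022). This is combined with hyperbolization and with surgery theorems for the Yamabe invariant. We also consider the macroscopic form of the conjecture, where the curvature bound is replaced by a bound on the volumes of unit balls in the universal cover. In that setting, our examples and a theorem of Braun and Sauer show that the volume bounds a combination of Pontryagin numbers linearly if and only if it is a multiple of the signature.
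\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A recurring theme in Riemannian geometry is that a manifold with controlled curvature needs a large volume in order to have complicated topology. If the sectional curvature lies between $-1$ and~$1$, then by Chern--Weil theory the Euler characteristic and the Pontryagin numbers are at most a constant times the volume. A lower bound on the scalar curvature gives no such estimate in general, as one sees by shrinking a complex projective space. It is expected to be much more restrictive on \emph{aspherical} manifolds, those with a contractible universal cover. One of the conjectures made by Gromov in this direction~\cite[\S3.13]{Gro23} reads as follows, after rescaling.

\begin{conjecture*}
For every $n$ there is a constant $c_n$, such that if $M$ is a closed oriented aspherical Riemannian $n$-manifold with $\Sc \geq -1$, then its Euler characteristic and all its Pontryagin numbers are at most $c_n \vol(M)$ in absolute value.
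\end{conjecture*}

Several neighboring statements are known. Under a lower bound on the Ricci curvature, the volume bounds the simplicial volume~\cite{Gro82}, and also the $L^2$-Betti numbers of an aspherical manifold~\cite{Sau09}. The latter control the Euler characteristic and the signature. Braun and Sauer~\cite{BS21} proved both inequalities under a \emph{macroscopic} scalar curvature bound, which is an upper bound on the volumes of unit balls in the universal cover. For the scalar curvature itself, the bound on the simplicial volume was conjectured in~\cite[3.A]{Gro86}. It has recently been proved for K\"ahler surfaces~\cite{MZZ26}, and a proof in all dimensions is announced in~\cite{Ope26}. None of these results covers Pontryagin numbers other than the signature.

Another line of work measures the size of a manifold by the number of simplices in a triangulation. If the valence is bounded, then the Pontryagin numbers are at most linear in this number. Manin and Weinberger~\cite[\S2.1]{MW23} constructed manifolds of dimension $8k$ whose Pontryagin numbers are quadratic in the size of a bounded valence triangulation of the complement of a ball. They used them to show that some triangulated spheres are hard to fill. These manifolds are simply connected, but they are the closest precedent for our construction, and we begin from a variant of them.

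Our tool for turning triangulations into metrics comes from the study of random submanifolds. Even-Zohar and Hass~\cite{EH22} showed that every coloring of the vertices of a combinatorial manifold divides it into \emph{color classes}, which are submanifolds that meet along submanifolds. No general position is required, and the triangulation of each class is determined by the nearby simplices. We apply this to a deterministic coloring that uses many colors, each of them a bounded number of times. There are then only finitely many possible color classes, and a metric can be chosen in advance for each one.

\medskip
In this paper we show that the Characteristic Numbers Conjecture is false. Here is an outline of the counterexamples.

\smallskip
\noindent
\textbf{Main Construction} (Propositions \ref{metric}, \ref{telescope}, \ref{sum})
We start with a simply connected manifold $E_j$ that has a Pontryagin number of size at least~$2^j$. It consists of a chain of $O(j)$ bounded pieces, together with a cone on the boundary of the chain. Hyperbolization turns $E_j$ into an aspherical manifold $M_j$ with the same Pontryagin numbers. The connected sum of $M_j$ with copies of $\pm E_j$ is formed at the cone points, so that these disappear. This sum is a chain of $O(j)$ bounded color classes, and hence has a metric of bounded curvature and volume~$O(j)$. Finally, the extra summands are removed by surgery, which preserves the lower bound on the scalar curvature.
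\smallskip

We treat chains of color classes in Section~\ref{layers}, the manifolds $E_j$ in Section~\ref{telescopes}, and their hyperbolizations in Section~\ref{aspherical}. The surgery step is carried out in Section~\ref{scalar}, and gives our main result.

\smallskip
\noindent
\textbf{Theorem~\ref{main}.}
\textit{Let $n=4m \geq 8$. There are closed aspherical spin $n$-manifolds $M_1,M_2,\dots$ with Riemannian metrics such that $\Sc \geq -1$ and $\vol(M_j) = O(j)$, while $|p_1p_{m-1}[M_j]| \geq 2^j$.}
\smallskip

Thus no polynomial in the volume can replace the conjectured linear bound. In Section~\ref{which} we ask which characteristic numbers might still satisfy the conjecture.

\smallskip
\noindent
\textbf{Theorem~\ref{all}.}
\textit{Every rational linear combination of Pontryagin numbers that is not a multiple of the signature can be exponentially large in the volume, on closed oriented aspherical manifolds with $\Sc \geq -1$.}
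\smallskip

The same examples show that these numbers are not bounded by any polynomial in the simplicial volume (Remark~\ref{simplicial}). They also violate the macroscopic form of the conjecture, for which we obtain a complete answer.

\smallskip
\noindent
\textbf{Theorem~\ref{macro}.}
\textit{A rational linear combination of Pontryagin numbers is linearly bounded by the volume, on closed oriented aspherical manifolds under every macroscopic scalar curvature bound, if and only if it is a multiple of the signature.}
\smallskip

Our method says nothing about the Euler characteristic or the signature under the original hypothesis $\Sc \geq -1$. In particular, it does not apply in dimension four.

\section{Layered Manifolds}
\label{layers}

This section uses color classes to construct metrics of bounded curvature and small volume. Manifolds are compact, apart from universal covers and collars. A smooth manifold carries its Whitehead PL structure, and by a \emph{triangulation} we mean a combinatorial manifold that is PL-homeomorphic to it.

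We recall the construction of~\cite{EH22}. Suppose that the vertices of a simplicial complex are colored. Give each point of the complex the colors of those vertices at which its barycentric coordinate is largest. The \emph{color class} of a set of colors consists of the points that have all of them. It is a subcomplex of the barycentric subdivision, spanned by the barycenters of the faces in which all these colors appear. We need only the following case.

\begin{lemma}[{\cite[Lemmas 4, 6, 7]{EH22}}]
\label{classes}
Let the vertices of a closed combinatorial $n$-manifold be colored with two colors, where $n \geq 2$. Then the class of each color is a PL $n$-dimensional submanifold. The $2$-color class is a closed PL $(n-1)$-dimensional submanifold, and is the boundary of both.
\end{lemma}

\begin{definition}
\label{layering}
A \emph{layering} of \emph{length} $\ell$ and \emph{width} $w$ of a simplicial complex is a coloring of its vertices by $\{1,\dots,\ell\}$, in which every color is used at most $w$ times, and the colors of adjacent vertices differ by at most one.
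\end{definition}

In a layered complex every vertex has fewer than $3w$ neighbors. To pass from a layering to a metric we use two facts from smoothing theory~\cite{HM74}.
\begin{enumerate}
\item[(S1)]
Let $F$ be a closed PL hypersurface with a bicollar in a PL manifold~$M$. Every smoothing of $M$ is concordant to one that near $F$ is the product of a smoothing of $F$ and an interval. This smoothing of $F$ may be replaced by any concordant one.
\item[(S2)]
A compact PL manifold has finitely many concordance classes of smoothings, relative to a given smoothing of a collar of its boundary. Concordant smoothings are diffeomorphic relative to a smaller collar.
\end{enumerate}
The first is the product structure theorem. The finiteness in the second holds because the homotopy groups of $PL/O$ are finite. See~\cite[Appendix~A]{MW23} for a related smoothing result on triangulations of bounded valence.

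\begin{proposition}
\label{metric}
For every $n \geq 2$ and $w$ there is a constant $C(n,w)$ as follows. If a closed smooth $n$-manifold $M$ has a triangulation with a layering of length $\ell$ and width~$w$, then it has a Riemannian metric with sectional curvature in $[-1,1]$ and volume at most~$C(n,w)\,\ell$.
\end{proposition}

\begin{proof}
Let $R_i$ be the class of the color~$i$, and let $F_i = R_i \cap R_{i+1}$, with $F_0=F_\ell=\varnothing$. Applying Lemma~\ref{classes} to the 2-coloring that separates $i$ from all other colors shows that $R_i$ is a PL $n$-manifold. Applying it to the 2-coloring that separates $\{1,\dots,i\}$ from $\{i+1,\dots,\ell\}$ shows that $F_i$ is a closed PL hypersurface with a collar on each side. No simplex has three colors, so the $F_i$ are disjoint and $\partial R_i = F_{i-1} \sqcup F_i$.

Label the vertices of each color by distinct numbers in $\{1,\dots,w\}$. The complex $F_i$ is determined by the labeled subcomplex on the colors $i$ and $i+1$. The complex~$R_i$, together with the inclusions of $F_{i-1}$ and~$F_i$, is determined by the labeled subcomplex on the colors $i-1$, $i$ and~$i+1$. Hence there is a finite list of closed PL $(n-1)$-manifolds, and a finite list of PL cobordisms between them, such that $M$ is obtained by gluing $\ell$ cobordisms from the list along identity maps. Both lists depend only on $n$ and~$w$.

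For every listed $(n-1)$-manifold, choose one smoothing in each concordance class, and a Riemannian metric on it. For every listed cobordism, and every way to assign chosen smoothings to its two ends, choose one smoothing in each relative concordance class. Give it a metric that near the boundary is the product of the chosen metric and an interval. By~(S2), this is a finite collection of Riemannian cobordisms.

By (S1), we may assume that the smoothing of $M$ is a product near each~$F_i$, with one of the chosen smoothings on~$F_i$. By (S2), $M$ is then diffeomorphic to a union of $\ell$ members of our collection, glued by isometries. The curvature of this union and the volume of each member are bounded in terms of $n$ and~$w$. A rescaling completes the proof.
\end{proof}

\section{Telescopes}
\label{telescopes}

By Proposition~\ref{metric} and Chern--Weil theory, the Pontryagin numbers of a closed manifold with a layering of fixed width are at most linear in the length. We now show that this fails if the layering is given only on the complement of a ball. From here through Section~\ref{scalar} we fix $n=4m \geq 8$. A quantity is called \emph{bounded} if it has a bound that depends on $n$ but not on the parameter~$j$.

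\begin{proposition}
\label{telescope}
For every $j \geq 1$ there is a closed oriented smooth manifold $E_j = N_j \cup D^n$, the union of a manifold $N_j$ and a ball along their common boundary, such that:
\begin{enumerate}
\item $N_j$ has a triangulation with a layering of length $j+2$ and bounded width.
\item $N_j$ is homotopy equivalent to a wedge of spheres of dimensions $4$ and~$n-4$.
\item The signature of $E_j$ is zero, and $|p_1p_{m-1}[E_j]| \geq 2^j$.
\end{enumerate}
\end{proposition}

As in~\cite[\S2.1]{MW23}, we thicken two cycles that meet once and carry Pontryagin classes. The difference is that one of our cycles runs through a mapping telescope of maps of degree two, so that its last cell has multiplicity~$2^j$. Repeated doubling of this kind is a familiar source of exponential growth in quantitative topology, see for example~\cite{FK14}. The other cycle lies in a fixed manifold, provided by classical surgery theory.

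\begin{lemma}
\label{base}
There is a smooth $n$-manifold $U$ such that $(U,\partial U)$ is homotopy equivalent to $(S^{n-4}\times D^4,\, S^{n-4}\times S^3)$, and $p_{m-1}(U) \neq 0$ in $H^{n-4}(U;\mathbb{Z}) \cong \mathbb{Z}$.
\end{lemma}

\begin{proof}
There is a stable vector bundle over $S^{4m-4}$ with $p_{m-1} \neq 0$. Since the stable homotopy groups of spheres are finite in positive degrees, a nonzero multiple $\xi$ of this bundle is fiber homotopy trivial. Transversality gives a normal map of degree one to $S^{n-4} \times D^4$, under which $\xi$ pulls back to the stable normal bundle of the source. The target and its boundary are simply connected, and $n \geq 6$. By the $\pi$--$\pi$ theorem~\cite[Theorem~3.3]{Wal70}, surgery on the source and its boundary turns this normal map into a homotopy equivalence of pairs. Its source is the required~$U$.
\end{proof}

\subsubsection*{The Pieces}
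Let $A = S^3 \times D^{n-4}$. We use three kinds of pieces, each with one or two marked embeddings of $A$ in its boundary. Since $n-1 \geq 7$, any two maps of $S^3$ to such a boundary are homotopic to disjoint embeddings. These extend to embeddings of~$A$, because every vector bundle over $S^3$ is trivial.
\begin{itemize}
\itemsep0.25em
\item The \emph{base} is the manifold~$U$. It has an outgoing copy of~$A$, whose core generates $\pi_3(\partial U) \cong H_3(\partial U) \cong \mathbb{Z}$.
\item The \emph{block} is $B = S^3 \times D^{n-3}$. It has an outgoing copy of $A$ whose core is a generator of~$\pi_3(B)$, and a disjoint incoming copy whose core is twice that generator.
\item The two \emph{caps} $D_0$ and $D_1$ are copies of the 4-handle $D^4 \times D^{n-4}$, with its attaching region as the incoming copy of~$A$. In $D_0$ this region is parametrized by the identity. In $D_1$ it is parametrized by $(x,y) \mapsto (x,\rho(x)y)$, where $\rho:S^3 \to SO(3) \subset SO(n-4)$ is the double cover.
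\end{itemize}
Form the chain
$$ W_\epsilon \;=\; U \,\cup\, B_1 \,\cup\, \dots \,\cup\, B_j \,\cup\, D_\epsilon \;, \qquad \epsilon \in \{0,1\} $$
where the $B_i$ are copies of~$B$. The outgoing copy of $A$ in each piece is identified with the incoming copy in the next one, and corners are rounded. Thus $W_0$ and $W_1$ are obtained from the same manifold $V = U \cup B_1 \cup \dots \cup B_j$, by attaching a 4-handle along the same sphere with two different framings. We orient both by an orientation of~$V$.

Let $c_0$ be the outgoing core of $U$, and let $c_i$ be that of~$B_i$. The cycle $c_0$ bounds a 4-chain $\gamma_0$ in~$U$, and $2c_i - c_{i-1}$ bounds a 4-chain $\gamma_i$ in~$B_i$. The chain $\gamma = \gamma_0 + \sum_{i=1}^j 2^{i-1}\gamma_i$ in $V$ has boundary~$2^jc_j$. Let $d$ be the core of the cap, oriented so that $\partial d = -c_j$. We consider the classes
$$ b \;=\; [\gamma + 2^j d\,] \;\in\; H_4(W_\epsilon) \;, \qquad u \;\in\; H_{n-4}(W_\epsilon) $$
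where $u$ comes from a generator of~$H_{n-4}(U)$.

\begin{lemma}
\label{sphere}
The manifold $W_\epsilon$ is homotopy equivalent to $S^4 \vee S^{n-4}$, and $b$ and $u$ form a basis of its reduced homology. We have $u \cdot b = \pm 1$, and if $n=8$ then $u \cdot u = 0$. The boundary $\partial W_\epsilon$ is a homotopy sphere.
\end{lemma}

\begin{proof}
Each block deformation retracts to its outgoing copy of~$A$. Therefore, the union $H = B_1 \cup \dots \cup B_j \cup D_\epsilon$ deformation retracts to the cap, and is contractible. It follows that $W_\epsilon = U \cup_A H$ has the homotopy type of $U$ with a 4-cell attached along~$c_0$. Since $U \simeq S^{n-4}$ is 3-connected, this is $S^4 \vee S^{n-4}$. The Mayer--Vietoris boundary of $b$ generates~$H_3(A)$, so $b$ and $u$ form a basis.

The part of $b$ in $U$ is~$\gamma_0$. It generates $H_4(U,\partial U) \cong \mathbb{Z}$, because its boundary generates~$H_3(\partial U)$. Lefschetz duality in $U$ gives $u \cdot b = \pm1$. If $n=8$ then $u \cdot u = 0$, as in~$S^4 \times D^4$. In all cases the intersection pairing on the reduced homology of $W_\epsilon$ is unimodular, so $\partial W_\epsilon$ is a homology sphere.

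The boundary of each piece is simply connected. It remains so after the marked copies of $A$ are removed, since their cores have codimension $n-4 \geq 4$. These complements are glued in a chain, along copies of the connected manifold~$\partial A$, to form~$\partial W_\epsilon$. By van Kampen's theorem, $\partial W_\epsilon$ is simply connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{telescope}]
Let $t$ be the order of the finite group of homotopy $(n-1)$-spheres~\cite{KM63}. Let $N_j$ be the boundary connected sum of $t$ copies of~$W_\epsilon$, where $\epsilon$ is chosen below. The sums are taken along two fixed disks in $\partial U \setminus A$. Then $\partial N_j$ is the standard sphere, and we attach a ball to obtain~$E_j$. Lemma~\ref{sphere} gives~(2). It also shows that the signature vanishes: the middle homology is zero if $n>8$, and if $n=8$ then the copies of $u$ span an isotropic subgroup of half the rank.

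We next compute the Pontryagin number. Choose the sign of $u$ so that $u \cdot b=1$, and put
$$ \alpha \;=\; \langle p_{m-1}(U), u \rangle \;\neq\; 0 \;, \qquad \beta_\epsilon \;=\; \langle p_1(W_\epsilon), b \rangle \;. $$
Both $W_0$ and $W_1$ deformation retract to $V \cup d$. Their tangent bundles agree over~$V$, and their extensions over $d$ differ by the bundle on $S^4$ with clutching function~$\rho$. That bundle has $p_1 = \pm 4$, and $d$ has multiplicity $2^j$ in~$b$. Hence
$$ |\beta_1 - \beta_0| \;=\; 4 \cdot 2^j \;. $$
If $n>8$ then $p_1p_{m-1}[E_j] = t\,\alpha\beta_\epsilon$. If $n=8$ and $e = b \cdot b$, then inverting the intersection matrix $\left(\begin{smallmatrix}0&1\\1&e\end{smallmatrix}\right)$ gives $p_1^2[E_j] = t\,(2\alpha\beta_\epsilon - e\alpha^2)$.

In the latter case, $e$ does not depend on~$\epsilon$. Indeed, take distinct interior points $y,y'$ on the axis of $D^4$ that is fixed by~$SO(3)$. Represent $b$ by two cycles, which meet the cap in $2^j(D^4 \times \{y\})$ and $2^j(D^4 \times \{y'\})$, and are in general position in~$V$. The spheres $S^3 \times \{y\}$ and $S^3 \times \{y'\}$ are attached to $V$ in the same way for both caps, so the same chains in $V$ serve for both values of~$\epsilon$. All intersections of the two cycles lie in~$V$, and the claim follows.

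For every $n$, then, the two possible values of $p_1p_{m-1}[E_j]$ differ by at least $4 \cdot 2^j$. We choose $\epsilon$ so that the absolute value is at least~$2^j$, which proves~(3).

It remains to triangulate~$N_j$. Fix smooth triangulations of $A$ and of the disk used in the boundary sums. Transfer them to the marked regions of $U$, $B$, $D_0$ and~$D_1$, and extend them first over the boundaries and then over the interiors of these four manifolds~\cite[\S10]{Mun66}. After a barycentric subdivision, the triangulated pieces glue to a triangulation of~$N_j$. Give index $1$ to the copies of~$U$, index $i+1$ to the copies of~$B_i$, and index $j+2$ to the caps. Color each vertex by the least index of a piece that contains it. Pieces that meet have equal or consecutive indices, and there are $t$ pieces of each index. This is a layering of bounded width, which proves~(1).
\end{proof}

\section{Aspherical Manifolds}
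\label{aspherical}

We make $E_j$ aspherical by Gromov's hyperbolization~\cite{Gro87}, in the form given by Davis and Januszkiewicz~\cite{DJ91}, who use a fiber product due to Williams~\cite{Wil63}. This construction also has a description in terms of colors.

Let $\Delta$ be the $n$-simplex with vertices $e_0,\dots,e_n$. Let $E$ be a closed combinatorial $n$-manifold, with barycentric subdivision~$E'$. Color the barycenter of each $i$-dimensional face by~$i$. This defines a simplicial map $c:E' \to \Delta$, which is an isomorphism on every $n$-simplex.

\begin{definition}
\label{fiber}
Given a map $f:X \to \Delta$, assign to $(x,y) \in X \times E$ the colors $i$ for which the difference of barycentric coordinates $f_i(x)-c_i(y)$ is largest. These differences sum to zero, so the class of all $n+1$ colors is
$$ h(E) \;=\; \{(x,y) \in X \times E \;|\; f(x) = c(y)\} \;. $$
It is a union of copies of~$X$, one \emph{over} each $n$-simplex of~$E'$. We denote its projection to $E$ by~$\pi$, and write $X_\tau = f^{-1}(\tau)$ for a face $\tau$ of~$\Delta$.
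\end{definition}

\begin{theorem}[{\cite[\S1 and \S4c]{DJ91}}]
\label{dj}
For every $n \geq 1$ there are a compact PL $n$-manifold $X$ and a PL map $f:X \to \Delta$ with the following properties.
\begin{enumerate}
\item For every face $\tau$ of~$\Delta$, the set $X_\tau$ is a PL manifold of dimension $\dim \tau$, with boundary~$f^{-1}(\partial\tau)$.
\item If $E$ is a closed connected oriented combinatorial $n$-manifold, then $h(E)$ is a closed connected oriented aspherical PL $n$-manifold.
\item The map $\pi:h(E) \to E$ has degree one, and the stable PL tangent bundle of $h(E)$ is the pullback of that of~$E$.
\end{enumerate}
\end{theorem}

We fix such an $X$ in each dimension. If $E$ is smooth, then by (3) and smoothing theory~\cite{HM74}, $h(E)$ has a smoothing whose stable tangent bundle is~$\pi^*TE$. We always use this smoothing. Then $h(E)$ has the same Pontryagin numbers as~$E$, and it is spin if $E$ is.

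Let $K$ be the layered triangulation of~$N_j$. We triangulate $E_j$ by $K \cup (v \ast \partial K)$, where $v$ is a new vertex, and define
$$ M_j \;=\; h(E_j) \;. $$
All vertices of $E_j$ other than $v$ have bounded valence. The next proposition removes the points of $M_j$ that lie over~$v$.

\begin{proposition}
\label{sum}
There is a connected sum $M_j^\sharp$ of $M_j$ with finitely many copies of $E_j$ and~$-E_j$, that has a triangulation with a layering of length $j+2$ and bounded width.
\end{proposition}

\begin{proof}
We have $c(v)=e_0$. By Theorem~\ref{dj}(1), $X_{e_0}$ is a finite set $\{x_1,\dots,x_r\}$, and the points of $M_j$ over $v$ are the~$(x_i,v)$. We first describe $X$ near these points. This part of the proof does not involve~$j$.

Triangulate $X$ so that every $X_\tau$ is a subcomplex, and take the second barycentric subdivision. Let $\Delta_0$ be the facet of $\Delta$ opposite to~$e_0$. The closed stars $\st(x_i)$ are disjoint from each other and from~$X_{\Delta_0}$. Let $\Lambda_i$ be the link of~$x_i$, and for a nonempty face $\tau$ of~$\Delta_0$ put
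$$ \Lambda_{i,\tau} \;=\; \Lambda_i \cap X_{e_0 \ast \tau} \;. $$
This is the link of a boundary vertex of the PL manifold $X_{e_0 \ast \tau}$. Hence it is a PL ball of dimension $\dim\tau$, and its boundary is the union of the $\Lambda_{i,\tau'}$ over the proper faces $\tau'$ of~$\tau$. These balls intersect in the same pattern as the faces of~$\Delta_0$. Extending by cones, in order of increasing dimension, we obtain a PL homeomorphism $\psi_i:\Lambda_i \to \Delta_0$ that takes each $\Lambda_{i,\tau}$ onto~$\tau$. Keeping the sets $\st(x_i)$ and $\Lambda_i$ fixed, we subdivide $X$ further, so that each $\psi_i$ is linear on simplices and each $X_\tau$ is a full subcomplex. The copies of this triangulation of $X$ give a triangulation of~$M_j$.

Now consider the disjoint subcomplexes
$$ G_i \;=\; \{(x,y) \in M_j \;|\; x \in \st(x_i),\; y \in \st_{E_j'}(v)\} \;. $$
Each $G_i$ is a cone with apex $(x_i,v)$. Its base $S_i$ is a union of copies of~$\Lambda_i$, one over each $n$-simplex $\sigma$ of $E_j'$ that contains~$v$. Map the copy over $\sigma$ to the face of $\sigma$ opposite to $v$ by $(c|_\sigma)^{-1} \circ \psi_i$. The copies over $\sigma$ and $\sigma'$ are glued along $\Lambda_{i,\tau}$ exactly when $c(\sigma \cap \sigma') = e_0 \ast \tau$. Therefore these maps combine to a PL homeomorphism from $S_i$ to the link of $v$ in~$E_j'$. That link is isomorphic to the barycentric subdivision of~$\partial K$, by sending the barycenter of $v \ast \eta$ to the barycenter of~$\eta$. Together we obtain a PL homeomorphism
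$$ \Psi_i \;:\; S_i \;\to\; \partial N_j $$
which takes the part of $S_i$ over $v \ast \eta$ into~$\eta$, for every simplex $\eta$ of~$\partial K$. In particular, $S_i$ is a PL sphere and $G_i$ is a PL ball.

Remove the interior of each $G_i$ from~$M_j$, and glue in a copy of $N_j$ by~$\Psi_i$. Since $N_j$ is the complement of a ball in~$E_j$, the result is the PL manifold underlying a smooth connected sum $M_j^\sharp$ of $M_j$ and $r$ copies of~$\pm E_j$. The map $\Psi_i$ carries the triangulation of $S_i$ to a subdivision of~$\partial K$, with a bounded number of simplices in each simplex of~$\partial K$. We extend this subdivision to the $i$th copy of~$K$, by coning the remaining simplices from their barycenters in order of increasing dimension. This triangulates~$M_j^\sharp$.

It remains to find a layering. For an $n$-simplex $\eta$ of $K \cup (v \ast \partial K)$, let $P_\eta \subset M_j^\sharp$ consist of what is left of $\pi^{-1}(\eta)$, together with the $r$ new copies of $\eta$ if $\eta \in K$. These subcomplexes cover~$M_j^\sharp$, and each has a bounded number of vertices. We claim that if $P_\eta$ meets~$P_{\eta'}$, then $\eta$ and $\eta'$ share a vertex of~$K$. If the two preimages meet, this holds because no point over $v$ is left. If new copies of $\eta$ and $\eta'$ meet, then they lie in the same copy of~$K$. If the preimage of $\eta$ meets a new copy of~$\eta'$, then they meet in some~$S_i$. In that case $\eta = v \ast \eta_0$, and $\Psi_i$ takes the common point into $\eta_0 \cap \eta'$. This proves the claim.

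For each vertex $z$ of $M_j^\sharp$ choose a simplex $\eta$ with $z \in P_\eta$, and give $z$ the color that some vertex of $\eta$ has in the layering of~$K$. A given color of $K$ appears in a bounded number of simplices~$\eta$, so it is used a bounded number of times in~$M_j^\sharp$. Two adjacent vertices of $M_j^\sharp$ lie in a common $P_{\eta''}$, and by the claim each of their chosen simplices shares a vertex of $K$ with~$\eta''$. Hence their colors differ by at most three. Replacing each color $i$ by $\lceil i/3 \rceil$ gives the required layering.
\end{proof}

\begin{corollary}
\label{sharpmetric}
The manifold $M_j^\sharp$ has a metric with sectional curvature in $[-1,1]$ and volume at most~$Cj$, where $C$ depends only on~$n$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{metric} to the layering of Proposition~\ref{sum}.
\end{proof}

\begin{remark}
Corollary~\ref{sharpmetric} forces the Pontryagin numbers of $M_j^\sharp$ to be~$O(j)$. So for large $j$ the simply connected summands cancel the Pontryagin numbers of~$M_j$. The point of the next section is that scalar curvature does not detect these summands.
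\end{remark}

\section{Scalar Curvature}
\label{scalar}

For a closed connected smooth manifold $M$ of dimension $n \geq 3$, let
$$ \nu(M) \;=\; \inf\,\{ \vol(M,g) \;|\; \Sc_g \geq -1 \} \;. $$
This is a standard reformulation of the negative part of the Yamabe invariant $Y(M)$, namely $\nu(M) = |\min\{Y(M),0\}|^{n/2}$. One inequality comes from rescaling metrics of constant scalar curvature, and the other from a lemma of Kobayashi~\cite{Kob87}, see~\cite[\S1 and \S3]{PY99}. We use three known properties of the Yamabe invariant, which we state in terms of~$\nu$.
\begin{enumerate}
\item[(Y1)] $\nu(M \# M') \leq \nu(M) + \nu(M')$, by Kobayashi~\cite{Kob87}.
\item[(Y2)] Surgery on a sphere of codimension at least three does not increase~$\nu$. This is due to Petean and Yun~\cite[Corollary~1]{PY99} if $Y(M) \leq 0$, and to Gromov--Lawson and Schoen--Yau if $Y(M)>0$, see~\cite{GL80}.
\item[(Y3)] If $M$ is simply connected and $n \geq 5$ then $\nu(M)=0$, by Petean~\cite{Pet00}.
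\end{enumerate}

\begin{lemma}
\label{undo}
The manifold $M_j$ is obtained from $M_j^\sharp$ by connected sums with simply connected manifolds, followed by surgeries on spheres of dimensions $4$ and~$n-4$.
\end{lemma}

\begin{proof}
For every summand $\pm E_j$ of $M_j^\sharp$, add a summand~$\mp E_j$. This gives the connected sum of $M_j$ with copies of $E_j \# (-E_j) = \partial(N_j \times [0,1])$. Remove an open ball from the interior of $N_j \times [0,1]$. What remains is a simply connected cobordism of dimension $n+1$ between the simply connected manifolds $S^n$ and $E_j \# (-E_j)$. Its homology relative to $S^n$ is free, and lies in degrees $4$ and~$n-4$. By Smale's theorem on minimal handle decompositions~\cite{Sma62}, it is built on $S^n$ from handles of these two indices. Read from the other end, it turns $E_j \# (-E_j)$ into $S^n$ by surgeries on spheres of dimensions $n-4$ and~$4$. These surgeries can be made away from the ball used for the connected sum.
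\end{proof}

\begin{theorem}
\label{main}
For every $n=4m \geq 8$ there is a constant $C$ such that for all $j \geq 1$, the closed aspherical spin manifold $M_j$ has a Riemannian metric with
$$ \Sc \;\geq\; -1 \;, \qquad \vol(M_j) \;\leq\; Cj \;, \qquad |p_1p_{m-1}[M_j]| \;\geq\; 2^j \;. $$
In particular, the Characteristic Numbers Conjecture is false in dimension~$n$.
\end{theorem}

\begin{proof}
By Theorem~\ref{dj}, $M_j$ is aspherical and has the Pontryagin numbers of~$E_j$. It is spin since $E_j$ is 3-connected. The last inequality is then Proposition~\ref{telescope}(3).

The connected sums in Lemma~\ref{undo} do not increase~$\nu$, by (Y1) and~(Y3). The surgeries have codimensions $n-4$ and~$4$, so they do not increase $\nu$ by~(Y2). Hence $\nu(M_j) \leq \nu(M_j^\sharp)$. The metric of Corollary~\ref{sharpmetric} has $\Sc \geq -n(n-1)$, and rescaling it by a fixed factor gives $\nu(M_j^\sharp) = O(j)$.
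\end{proof}

\begin{example}
Let $n=8$. The signature $(7p_2-p_1^2)/45$ of $M_j$ is zero, so its $\hat{A}$-genus is
$$ \hat{A}(M_j) \;=\; \frac{7p_1^2-4p_2}{5760}\,[M_j] \;=\; \frac{p_1^2[M_j]}{896} \;. $$
By the index theorem, the metric of Theorem~\ref{main} has at least $2^j/896$ linearly independent harmonic spinors, although $\Sc \geq -1$ and the volume is~$O(j)$.
\end{example}

\section{Which Numbers Are Bounded}
\label{which}

Theorem~\ref{main} concerns one Pontryagin number in each dimension. We now consider all rational linear combinations $P$ of Pontryagin numbers. These are the linear functionals on $\Omega_n \otimes \mathbb{Q}$, where $\Omega_\ast$ is the oriented cobordism ring.

\subsection{Other Pontryagin Numbers}

The statement below, and its reduction to generators of the cobordism ring, are modeled on a theorem of Kotschick~\cite{Kot10} for nonnegative sectional curvature. Let $s_k$ be the characteristic class of degree $4k$ given by the $k$th power sum of the Pontryagin roots. By Thom's theorem, classes $z_k \in \Omega_{4k}\otimes\mathbb{Q}$, one for each $k \geq 1$, are polynomial generators of $\Omega_\ast \otimes \mathbb{Q}$ provided that $s_k(z_k) \neq 0$ for all~$k$, see~\cite{MS74}.

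\begin{lemma}
\label{generator}
For every $m \geq 2$ there is a class $z_m \in \Omega_{4m} \otimes \mathbb{Q}$, with signature zero and $s_m(z_m) \neq 0$, such that the manifolds $M_j$ of dimension $4m$ satisfy $[M_j] = q_j z_m$ with $|q_j| \geq 2^j$.
\end{lemma}

\begin{proof}
We may compute in~$E_j$. Put $q_j = p_1p_{m-1}[E_j]$. By Proposition~\ref{telescope}(2), the reduced cohomology of $E_j$ lies in degrees $4$, $4m-4$ and~$4m$, and all products of classes of positive degree vanish below the top degree. Hence $s_1=p_1$ and $s_{m-1}=\pm(m-1)p_{m-1}$, and the only monomials in the $s_k$ that can be nonzero on $[E_j]$ are $s_1s_{m-1}$ and~$s_m$.

The total $L$-class is $\exp(\sum_k a_k s_k)$, where
$$ \sum_{k \geq 1} a_k x^{2k} \;=\; \log\frac{x}{\tanh x} \;, \qquad a_k \;=\; \frac{2^{2k}(2^{2k}-2)\,B_{2k}}{2k\,(2k)!} \;\neq\; 0 $$
and $B_{2k}$ are the Bernoulli numbers. Since the signature of $E_j$ is zero, the signature theorem gives
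$$ a_m\, s_m[E_j] \;+\; \kappa\, a_1a_{m-1}\; s_1s_{m-1}[E_j] \;=\; 0 $$
where $\kappa=\tfrac12$ if $m=2$ and $\kappa=1$ otherwise. So both $s_1s_{m-1}[E_j]$ and $s_m[E_j]$ are nonzero multiples of~$q_j$, with factors that do not depend on~$j$. The class $z_m = [E_j]/q_j$ is as required.
\end{proof}

\begin{theorem}
\label{all}
Let $P$ be a rational linear combination of Pontryagin numbers in dimension~$n$ that is not a multiple of the signature. Then there are a constant $C$ and closed oriented aspherical Riemannian $n$-manifolds $Z_1,Z_2,\dots$ with
$$ \Sc \;\geq\; -1 \;, \qquad \vol(Z_j) \;\leq\; Cj \;, \qquad |P(Z_j)| \;\geq\; 2^j \;. $$
\end{theorem}

\begin{proof}
By Lemma~\ref{generator}, $\Omega_\ast \otimes \mathbb{Q}$ is the polynomial ring on $[\mathbb{C}P^2], z_2, z_3, \dots$. The signature is a ring homomorphism that takes the first generator to $1$ and the others to~$0$. So its kernel in degree $n$ is spanned by the classes $z_m[Q]$, where $m \geq 2$ and $Q$ is a point or a product of complex projective spaces, of dimension $n-4m$. As $P$ is not a multiple of the signature, $P(z_m[Q]) \neq 0$ for one such pair.

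Let $T = h(Q)$ for some triangulation of~$Q$, or a point if $Q$ is a point. This is a closed smooth aspherical manifold with the same Pontryagin numbers as~$Q$. Let $M_j$ be the manifolds of dimension~$4m$. Then $M_j \times T$ is aspherical, and
$$ |P(M_j \times T)| \;\geq\; 2^j\, |P(z_m[Q])| \;. $$
Rescale the metric of Theorem~\ref{main} so that $\Sc \geq -\tfrac12$, and fix a metric on $T$ with the same bound. The product metric has $\Sc \geq -1$ and volume~$O(j)$. We take $Z_j = M_{j+j_0} \times T$ for a sufficiently large constant~$j_0$.
\end{proof}

\begin{remark}
\label{simplicial}
The manifold $M_j$ is made of $O(j)$ copies of~$X$, so $Z_j$ has a triangulation with $O(j)$ simplices. Its simplicial volume is therefore~$O(j)$. Thus on closed aspherical manifolds no such $P$ is bounded by a polynomial in the simplicial volume.
\end{remark}

\subsection{Macroscopic Scalar Curvature}

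For a closed connected Riemannian manifold $(M,g)$, let $V_g(R)$ be the supremum of the volumes of balls of radius $R$ in the universal cover. Braun and Sauer~\cite[Theorem~1.4]{BS21} proved that if $M$ is aspherical and $V_g(1) \leq V_1$, then its $L^2$-Betti numbers are at most $c(n,V_1)\vol(M,g)$. To test our examples against this hypothesis, we need a substitute for (Y1)--(Y3). It is given by the usual construction of long thin handles.

\begin{lemma}
\label{thin}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n \geq 5$. Let $\hat{M}$ be obtained from $M$ by a connected sum with a closed simply connected manifold, or by surgery on a $k$-sphere with $2 \leq k \leq n-3$. For all $R > R' > 0$ and $\delta>0$, there is a metric $\hat{g}$ on $\hat{M}$ with
$$ \vol(\hat{M},\hat{g}) \;\leq\; \vol(M,g)+\delta \;, \qquad V_{\hat{g}}(R') \;\leq\; V_g(R)+\delta \;. $$
\end{lemma}

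\begin{proof}
Since $R'<R$ and $\delta>0$, we are free to make sufficiently small $C^0$ perturbations of the metrics. Let $S$ be the surgery sphere, or the point at which the sum is taken, in which case we set $k=0$. After such a perturbation, the $\varepsilon$-neighborhood $T_\varepsilon$ of $S$ is isometric to $S \times D^{n-k}(\varepsilon)$ for all small~$\varepsilon$, where the product structure represents the given framing.

We replace $T_\varepsilon$ by a piece $H_\varepsilon$ with an isometric boundary. For a surgery, take $H_\varepsilon = D^{k+1} \times S^{n-k-1}(\varepsilon)$, where $D^{k+1}$ has a fixed metric with a boundary collar isometric to $S \times [0,3R]$. We call the part of $H_\varepsilon$ beyond this collar its \emph{tip}. For a connected sum, fix a metric on the punctured summand that admits a 1-Lipschitz map to the Euclidean unit ball, isometric near the boundary. Let $H_\varepsilon$ be its rescaling by~$\varepsilon$, with an empty tip. In both cases $\vol(H_\varepsilon) \to 0$ as $\varepsilon \to 0$.

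The spaces $T_\varepsilon$, $H_\varepsilon$ and their common boundary are simply connected. So the universal cover of $\hat{M}$ is obtained from the universal cover $\widetilde{M}$ of $M$ by making this replacement in every lift of~$T_\varepsilon$. Away from the tips, it has a map to $\widetilde{M}$ that does not increase lengths of paths. This map is the identity outside the new pieces, and sends each new piece into the lift of $T_\varepsilon$ that it replaced. It is given by collapsing the collar, or by the chosen 1-Lipschitz map.

A ball of radius at most $R$ in the new cover either lies in a single lift of~$H_\varepsilon$, or avoids all the tips. In the second case it is mapped into a ball of the same radius in~$\widetilde{M}$. The number of lifts of $T_\varepsilon$ that meet such a ball has a bound independent of~$\varepsilon$. In either case, the volume of our ball exceeds that of some ball of the same radius in $\widetilde{M}$ by at most a fixed multiple of~$\vol(H_\varepsilon)$. We take $\varepsilon$ small. The glued metric is continuous in collar coordinates along~$\partial H_\varepsilon$, and a last small perturbation makes it smooth.
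\end{proof}

\begin{theorem}
\label{macro}
Let $P$ be a rational linear combination of Pontryagin numbers in dimension~$n$. The following are equivalent.
\begin{enumerate}
\item For every $V_1$ there is a constant $c$ such that $|P(M)| \leq c\vol(M,g)$, for all closed oriented aspherical Riemannian $n$-manifolds $(M,g)$ with $V_g(1) \leq V_1$.
\item $P$ is a multiple of the signature.
\end{enumerate}
\end{theorem}

\begin{proof}
By Atiyah's $L^2$-index theorem~\cite{Ati76}, the absolute value of the signature is at most the middle $L^2$-Betti number. So (2) implies~(1), by the theorem of Braun and Sauer.

Suppose that $P$ is not a multiple of the signature, and let $Z_j = M_{j+j_0} \times T$ be as in the proof of Theorem~\ref{all}. By Bishop's inequality, the metrics on $M_j^\sharp$ from Corollary~\ref{sharpmetric} have $V_g(2)$ bounded independently of~$j$. Apply Lemma~\ref{thin} to each of the finitely many steps in Lemma~\ref{undo}, with radii that decrease from $2$ to~$1$ and errors that sum to at most~$1$. This gives metrics on $M_j$ with volume~$O(j)$, and with $V_g(1)$ bounded independently of~$j$. The same holds for their products with a fixed metric on~$T$, since a unit ball in a product lies in a product of unit balls. As $|P(Z_j)| \geq 2^j$, statement (1) fails.
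\end{proof}

\subsection{Discussion}

The exponential growth in Theorem~\ref{main} comes from the telescope, in which each doubling costs a fixed amount of volume after hyperbolization. We do not know whether this cost can be avoided.

\begin{question}
Are the Pontryagin numbers of a closed oriented aspherical $n$-manifold $M$ bounded by some function of~$\nu(M)$? Do they vanish if $\nu(M)=0$?
\end{question}

The surgeries of Section~\ref{scalar} preserve a lower bound on the scalar curvature, but give no control over the Ricci curvature. Hence our examples also leave open the following weaker form of the conjecture.

\begin{question}
Are the Pontryagin numbers of a closed oriented aspherical $n$-manifold with Ricci curvature at least $-1$ bounded by a dimensional constant times its volume?
\end{question}

\end{document}
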